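\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Reach}{\textup{\textsc{Reach}}}
\newcommand{\Tail}{\textup{\textsc{Tail}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf Locality of the critical probability follows from isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Schramm's locality conjecture, first proved by Easo and Hutchcroft: the critical probability of bond percolation is continuous on the space of infinite transitive graphs that are not one-dimensional. A single induction on cluster volumes covers all growth rates, with or without unimodularity. Its only geometric input is an elementary isoperimetric inequality. The induction step is built on a finite-size version of an exploration of Diskin, Easo, Radhakrishnan, Sudakov, and Tassion, which we prove in full.
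\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph. All our graphs are connected and locally finite, and they may have loops and parallel edges. \textbf{Bernoulli bond percolation} with parameter $p$ declares each edge \textbf{open} with probability $p$ and \textbf{closed} otherwise, independently. We write $\p_p=\p_p^G$ for its law, and call the components of the open subgraph \textbf{clusters}. The \textbf{critical probability} of an infinite graph is
\[
p_c(G)=\inf\bigl\{p:\p_p(\text{some cluster is infinite})>0\bigr\}.
\]
A graph is \textbf{transitive} if its automorphisms act transitively on its vertices. Schramm conjectured \cite[Conjecture 1.2]{BNP11} that, among transitive graphs with $p_c$ bounded away from $1$, a large ball determines $p_c$ up to a small error. Easo and Hutchcroft \cite{EH23} proved this in the following form. The purpose of this paper is to give a much simpler proof.

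\begin{thm}\label{thm:main}
Let $\cG^*$ be the space of infinite transitive graphs that are not one-dimensional. Then $0<p_c(G)<1$ for every $G\in\cG^*$, and $p_c(G_i)\to p_c(G)$ whenever $G_i\to G$ locally in $\cG^*$.
\end{thm}

Here $G_i\to G$ \textbf{locally} if, for each $R$, the rooted ball of radius $R$ in $G_i$ is isomorphic to that in $G$ for all but finitely many $i$. We write $\Gr(R)$ for the number of vertices in a ball of radius $R$, and call an infinite transitive graph \textbf{one-dimensional} if $\Gr(R)=O(R)$.

\begin{rk}
A one-dimensional graph has infinitely many spheres of bounded size, so its critical probability is $1$. Also, $\cG^*$ is closed under local limits, by Lemma~\ref{lem:growth} below. The theorem therefore applies to every convergent sequence of infinite transitive graphs with $p_c(G_i)<1$.
\end{rk}

\subsection{Previous work}

\noindent\textbf{Locality.}
The slab theorem of Grimmett and Marstrand \cite{GM90} is the ancestor of the conjecture. Special cases were proved for uniformly nonamenable graphs of large girth \cite{BNP11}, for abelian Cayley graphs \cite{MT17}, for graphs of uniform exponential growth and nonunimodular graphs \cite{Hut20}, and for graphs of polynomial growth \cite{CMT23}.

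The proof in \cite{EH23} quotes the nonunimodular and polynomial growth cases. It treats the remaining graphs by a multi-scale induction, raising $p$ slightly at each scale. At scales of fast growth it uses the two-ghost inequality and Talagrand's sharp threshold theorem. At scales of slow growth it also needs families of disjoint tubes. These are built from random walks, or from finitary structure theory \cite{BGT12,TT21} and a companion paper on presentations of groups. The recent version for site percolation \cite{TN26} follows the same plan, and we know of no other proof of the general theorem. We keep from \cite{EH23} the idea of an induction with summable sprinkling, but use none of these ingredients.

\medskip
\noindent\textbf{Supercritical sharpness.}
The work closest to ours in method is that of Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST26}, who bound the probability of a large finite cluster when $p>p_c$. They first show that it is not too unlikely for many boundary edges of a given set to touch an infinite cluster. To do so they create the touches one at a time. Each is grown from a fully open seed, found in an independent sprinkling at a place that the square-root trick shows to be midway between the set and the explored region. They then compare this lower bound with a cluster repulsion upper bound, following Hutchcroft \cite{Hut23} and Pete \cite{Pet08}.

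Both the exploration in Section~\ref{sec:touches} and the comparison in Section~\ref{sec:volume} are adapted from \cite{DERST26}. The results of that paper cannot be applied directly, because they assume that the graph percolates, which is what we have to prove about $G_i$.

\subsection{About the proof}

The difficult half of the theorem is upper semicontinuity. If $p>p_c(G)$ and $G_i$ is close to $G$, then in $G_i$ every connected set of $r$ vertices is very likely to be connected to at least $n$ vertices. Here $r$ is a constant and $n$ is as large as we like. We must pass from this finite $n$ to infinity. We do so by adding three observations to the method of \cite{DERST26}.

\medskip
\noindent\textbf{Large clusters can replace infinite ones.}
The exploration works when a touch is only required to lead to a cluster of size at least $n$. Moreover, its cost does not depend on $n$. We take the seeds to be segments of edge-disjoint paths, which makes that cost explicit and independent of the graph.

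\medskip
\noindent\textbf{Touches produce volume.}
A cluster that has $t$ such touches after a sprinkling of strength $\eta$ should have absorbed about $\eta t$ large clusters along the way. Its size should then be at least of order $\eta tn$, which can be far larger than $n$. Thus a hypothesis at volume $n$ controls clusters well beyond volume $n$. We will show that after sprinkling, each size $m$ between $\eta^{-60r}$ and $n^{11/10}$ has probability at most $\exp(-m^{1/10})$.

\medskip
\noindent\textbf{The output supplies the next input.}
This bound lets us take $r$ polynomial in $1/\eta$ at the next step. We can therefore use $\eta=k^{-2}$ at step $k$ while $n$ grows doubly exponentially. The total sprinkling is small if we start from a large $k$.

\medskip
The outside results that we use are Harris's inequality, Menger's theorem, the Chernoff bound, and the existence of Haar measure. For the easy half of the theorem, lower semicontinuity, we use the classical mean-field bound.

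\subsection{Organization and overview}

Section~\ref{sec:iso} proves the isoperimetric inequality. Section~\ref{sec:induction} states the induction step and deduces Theorem~\ref{thm:main} from it. Sections~\ref{sec:touches} and~\ref{sec:volume} prove the induction step.

Throughout, $\partial W$ is the set of edges with exactly one endpoint in $W$, and $K_S$ is the union of the clusters that meet the vertex set $S$, so that $S\subseteq K_S$. In a transitive graph, $o$ is a fixed vertex and $\theta_G(p)=\p_p^G(|K_o|=\infty)$.

\section{A universal isoperimetric inequality}\label{sec:iso}

The assumption that our graphs are not one-dimensional is used only through the next proposition.

\begin{prop}\label{prop:iso}
Every $G\in\cG^*$ satisfies
\begin{equation}\label{eq:iso}
|\partial W|\ge \tfrac16|W|^{1/5}\qquad\text{for every finite }W\subseteq V. \tag{Iso}
\end{equation}
\end{prop}

Elementary bounds of this kind are known \cite{DM11}, and we claim no novelty for this section. The growth exponent $\log_3 4$ given by the first lemma also appears in \cite{BFT17}.

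\begin{lem}\label{lem:growth}
If $G\in\cG^*$ then $\Gr(3R+1)\ge4\Gr(R)$ for every integer $R\ge0$.
\end{lem}

\begin{proof}
By transitivity there are arbitrarily long geodesics centred at $o$, so by compactness there is a bi-infinite geodesic $\gamma$ through $o$. If all vertices were within some distance $L$ of $\gamma$, we would have $\Gr(s)\le(2s+2L+1)\Gr(L)$ for all $s$, and $G$ would be one-dimensional. Hence some vertex $x$ is at distance exactly $2R+1$ from $\gamma$. Let $y\in\gamma$ be nearest to $x$, and let $y_-,y_+$ be the two vertices of $\gamma$ at distance $2R+1$ from $y$. The balls of radius $R$ around $x,y,y_-,y_+$ are disjoint and lie in the ball of radius $3R+1$ around $y$.
\end{proof}

The second lemma is the inequality of Coulhon and Saloff-Coste \cite{CS93}, which was extended to transitive graphs in \cite{Sal95,LMS08}. We include a proof that covers nonunimodular graphs, whose nonamenability goes back to \cite{SW90}.

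\begin{lem}\label{lem:CS}
Let $G$ be an infinite transitive graph and let $W$ be finite and non-empty. If $\Gr(R)\ge2|W|$ then $|\partial W|\ge|W|/(2R)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of permutations of $V$ induced by automorphisms. Under pointwise convergence it is locally compact, and the stabilizers $\Gamma_x$ are compact and open. Let $\mu$ be a left Haar measure.

Suppose first that $\mu(\Gamma_x)$ does not depend on $x$, and normalize it to be $1$. Then $\mu\{g:gx\in U\}=|U|$ for every vertex $x$ and set $U$. Let $o=x_0,\dots,x_j=x$ be a path of length $j\le R$. If $go\in W$ and $gx\notin W$, then for some $i<j$ the vertex $gx_i$ is one of the at most $|\partial W|$ vertices of $W$ that have a neighbour outside $W$. Hence
\[
\mu\{g:go\in W,\ gx\notin W\}\le R|\partial W|.
\]
For each $g$, at least half of the vertices $x$ within distance $R$ of $o$ have $gx\notin W$. Averaging over these $x$ gives $|W|/2\le R|\partial W|$.

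Otherwise there are neighbours $x,y$ with $\mu(\Gamma_x)\ne\mu(\Gamma_y)$. Call the ordered pairs $(gx,gy)$, $g\in\Gamma$, arrows. Each vertex has $a=[\Gamma_x:\Gamma_x\cap\Gamma_y]$ outgoing arrows and $b=[\Gamma_y:\Gamma_x\cap\Gamma_y]$ incoming arrows, and $a/b=\mu(\Gamma_x)/\mu(\Gamma_y)\neq1$. The numbers of arrows leaving and entering $W$ differ by $|a-b|\,|W|$, and both lie between $0$ and $|\partial W|$. So $|\partial W|\ge|W|$, which suffices because $R\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Let $W$ be non-empty, let $k$ be minimal with $4^k\ge2|W|$, and put $R=(3^k-1)/2$. Iterating Lemma~\ref{lem:growth} gives $\Gr(R)\ge4^k$. Since $3^5\le4^4$, we have $2R\le 4^{4k/5}\le(8|W|)^{4/5}\le6|W|^{4/5}$. Now apply Lemma~\ref{lem:CS}.
\end{proof}

\section{The induction on volume}\label{sec:induction}

\subsection{Definitions}

For $p\in(0,1)$ and $\eta\in(0,1/10]$, define the \textbf{sprinkled parameter}
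\[
\varphi_\eta(p)=1-(1-p)^{1+\eta}(1-\eta)^2.
\]
It is the parameter of the union of four independent configurations with parameters $p$, $1-(1-p)^\eta$, $\eta$, and $\eta$. For positive integers $r$ and $n$, we consider two statements about a graph:
\begin{align*}
\Reach(p,\eta,r,n):\quad&\p_p(|K_A|<n)\le \exp(-2\eta^{-2})&&\text{for every connected $A$ with $|A|=r$;}\\
\Tail(p,r,n):\quad&\p_p(|K_S|<n)\le\sum_{|S|\le m<n}\exp(-m^{1/10})&&\text{for every finite $S$ with $|S|\ge r$.}
\end{align*}
Both sides of the second inequality vanish when $|S|\ge n$.

\subsection{Statement of the induction step}

\begin{prop}[The induction step]\label{prop:step}
Let $G$ be an infinite graph satisfying \eqref{eq:iso}, let $p\in(0,1)$ and $\eta\in(0,1/10]$, and suppose that $\Reach(p,\eta,r,n)$ holds. Then
\[
\p_{\varphi_\eta(p)}(|K_S|=m)\le\exp(-m^{1/10})
\]
for every finite $S\subseteq V$ and every integer $m$ with $\eta^{-60r}\le m\le n^{11/10}$.
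\end{prop}

\subsection{Deduction of the main theorem}

We will apply Proposition~\ref{prop:step} with the parameters
\[
\eta_k=k^{-2},\qquad r_k=k^{50},\qquad n_k=\bigl\lceil\exp\bigl((11/10)^k\bigr)\bigr\rceil.
\]
Fix a universal constant $k_0\ge4$ such that, for all $k\ge k_0$,
\begin{equation}\label{eq:k0}
\sum_{m\ge r_k}\exp(-m^{1/10})\le\exp(-2\eta_k^{-2})
\qquad\text{and}\qquad
\eta_k^{-60r_k}\le n_k.
\end{equation}
This is possible because the sum is $O(e^{-k^5/2})$ while $\eta_k^{-2}=k^4$, and because $\eta_k^{-60r_k}=\exp(120k^{50}\log k)$.

Given $p\in(0,1)$ and $k\ge k_0$, set $p_k=p$ and $p_{j+1}=\varphi_{\eta_j}(p_j)$ for $j\ge k$. Let $p^{(k)}$ be the limit of this increasing sequence. The numbers $\lambda_j=3-\log(1-p_j)$ satisfy $\lambda_{j+1}\le(1+\eta_j)\lambda_j$, since $-2\log(1-\eta_j)\le3\eta_j$. As $\sum_j\eta_j<\infty$, it follows that
\begin{equation}\label{eq:total}
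p^{(k)}<1\qquad\text{and}\qquad\lim_{k\to\infty}p^{(k)}=p.
\end{equation}

\begin{cor}[A finite-size criterion]\label{cor:criterion}
Let $G$ be an infinite graph satisfying \eqref{eq:iso}, let $p\in(0,1)$, and let $k\ge k_0$. If $\Tail(p,r_k,n_k)$ holds, then $p_c(G)\le p^{(k)}$.
\end{cor}

\begin{proof}[Proof given Proposition~\ref{prop:step}]
We prove by induction that $\Tail(p_j,r_k,n_j)$ holds for all $j\ge k$. Assume it for $j$. Applying it to sets of size $r_j\ge r_k$ and using \eqref{eq:k0}, we obtain $\Reach(p_j,\eta_j,r_j,n_j)$. Every integer $m\in[n_j,n_{j+1})$ satisfies $\eta_j^{-60r_j}\le m\le n_j^{11/10}$. So for every finite $S$, monotonicity in $p$ and Proposition~\ref{prop:step} give
\[
\p_{p_{j+1}}(|K_S|<n_{j+1})\le\p_{p_j}(|K_S|<n_j)+\sum_{\max\{|S|,n_j\}\le m<n_{j+1}}\exp(-m^{1/10}).
\]
Together with the induction hypothesis, this yields $\Tail(p_{j+1},r_k,n_{j+1})$.

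Now take any $S$ with $|S|=r_k$. For every $j\ge k$ we have $\p_{p^{(k)}}(|K_S|<n_j)\le\p_{p_j}(|K_S|<n_j)\le\exp(-2\eta_k^{-2})$. Letting $j\to\infty$ shows that $K_S$ is infinite with positive probability at $p^{(k)}$.
\end{proof}

To start the induction we need a standard fact about the limit graph.

\begin{lem}\label{lem:start}
Let $G$ be an infinite transitive graph, let $p>p_c(G)$, and let $\delta>0$. There exists $r$ such that $\p_p(|K_A|<\infty)\le\delta$ for every set $A$ of $r$ vertices.
\end{lem}

\begin{proof}
Choose $j\ge 1$ with $(1-\theta_G(p))^j\le\delta/2$, and then $L$ with $j\,\p_p(L\le|K_o|<\infty)\le\delta/2$. A set $A$ of $r=j\Gr(2L)$ vertices contains $j$ vertices at pairwise distances greater than $2L$. For these vertices $v$, the events $\{|K_v|<L\}$ are independent, and each has probability at most $1-\theta_G(p)$. If $K_A$ is finite, then either all these events occur or one of the $j$ vertices has $L\le|K_v|<\infty$.
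\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:step}]
By Proposition~\ref{prop:iso}, all graphs in $\cG^*$ satisfy \eqref{eq:iso}.

\medskip
\noindent\textbf{Non-triviality.}
Let $G\in\cG^*$. Counting paths gives $p_c(G)\ge1/\deg(o)>0$. For the upper bound take $k=k_0$, and choose $p\in(0,1)$ with $1-p^{n_k}\le\exp(-n_k^{1/10})$. Every vertex is the start of a self-avoiding path of length $n_k$, so $\p_p(|K_S|<n_k)\le1-p^{n_k}$ for all non-empty $S$. Hence $\Tail(p,r_k,n_k)$ holds, and $p_c(G)\le p^{(k)}<1$ by Corollary~\ref{cor:criterion} and \eqref{eq:total}.

\medskip
\noindent\textbf{Upper semicontinuity.}
Let $G_i\to G$ in $\cG^*$, and let $p_c(G)<p<\bar p<1$. We make three choices, in this order.
\begin{enumerate}
\item Choose $\eta\in(0,1/10]$ such that $q:=\varphi_\eta(p)<\bar p$.
\item Let $r$ be given by Lemma~\ref{lem:start} for $G$, $p$, and $\delta=\exp(-2\eta^{-2})$. Then $\Reach(p,\eta,r,n)$ holds in $G$ for every $n$.
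\item Using \eqref{eq:total}, choose $k\ge k_0$ such that $q^{(k)}<\bar p$ and $r_k\ge\eta^{-60r}$.
\end{enumerate}
If $A$ is a connected set of $r$ vertices, the event $\{|K_A|<n_k\}$ is determined by the ball of radius $r+n_k$ around any vertex of $A$. By transitivity and local convergence, $\Reach(p,\eta,r,n_k)$ therefore holds in $G_i$ for all large $i$. For these $i$, Proposition~\ref{prop:step} gives
\[
\p_q^{G_i}(|K_S|=m)\le\exp(-m^{1/10})\qquad\text{for all finite $S$ and all }r_k\le m<n_k.
\]
Summing over $m$ shows that $\Tail(q,r_k,n_k)$ holds in $G_i$, so $p_c(G_i)\le q^{(k)}<\bar p$ by Corollary~\ref{cor:criterion}. Thus $\limsup_i p_c(G_i)\le p_c(G)$.

\medskip
\noindent\textbf{Lower semicontinuity.}
This part is well known (see \cite{DT16} and \cite[\S14.2]{Pete}), and we recall the argument. The mean-field bound \cite[Theorem 1.1]{DT16}, written with $p=1-e^{-\beta}$, states that every infinite transitive graph $H$ satisfies
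\[
\theta_H(p)\ge1-\frac{\log(1-p_c(H))}{\log(1-p)}\qquad\text{for }p_c(H)<p<1.
\]
If $\liminf_ip_c(G_i)<p<1$, there is therefore $c>0$ such that $\theta_{G_i}(p)\ge c$ for infinitely many $i$. Local convergence gives $\p_p^G(|K_o|\ge n)\ge c$ for every $n$, so $p_c(G)\le p$.
\end{proof}

\section{Touching large clusters}\label{sec:touches}

Let $W$ be a finite set of vertices and $\omega$ a configuration. An edge of $\partial W$ is an \textbf{$n$-touch} if its endpoint outside $W$ lies in a cluster of at least $n$ vertices in the restriction of $\omega$ to $V\setminus W$. Let $\Psi_n(W)=\Psi_n(W;\omega)$ be the number of $n$-touches. It depends only on the edges with no endpoint in $W$. In this section we prove the following finite-size counterpart of \cite[Proposition 2.1]{DERST26}.

\begin{prop}[Many touches are not too unlikely]\label{prop:touches}
Let $G$ be an infinite graph, let $p\in(0,1)$ and $\eta\in(0,1/10]$, and suppose that $\Reach(p,\eta,r,n)$ holds. Let $t$ be a positive integer, and let $W$ be a finite set such that $|\partial W'|\ge2t\eta^{-r-1}$ for every finite $W'\supseteq W$. Then
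\[
\p_{p'}\bigl(\Psi_n(W)\ge t\bigr)\ge\bigl(1-3e^{-1/\eta}\bigr)^t,\qquad\text{where }p'=1-(1-p)^{1+\eta}(1-\eta).
\]
\end{prop}

We assume these hypotheses for the rest of the section. Put
\[
\ell=\lceil\eta^{-r-1}\rceil,\qquad D=\{v:d(v,W)=1\},\qquad\Lambda=\{v:1\le d(v,W)\le2n+r\}.
\]
Any set of edges separating $W$ from $\{v:d(v,W)=n+r\}$ contains $\partial W'$ for some finite $W'\supseteq W$, so it has size at least $2t\eta^{-r-1}\ge t(\ell+1)$. By Menger's theorem, these two sets are joined by $t(\ell+1)$ edge-disjoint self-avoiding paths that meet them only at their ends. Remove the first vertex and first edge of each path, and call what remains a \textbf{spoke}. Each spoke lies in $\Lambda$, starts in $D$, stays within distance $n+r$ of $W$, and has at least $r+1$ vertices. The removed edges are distinct elements of $\partial W$.

\subsection{Finding a midpoint}

For $A,U\subseteq\Lambda$, let $X=X(A,U)$ be the set of vertices joined to $A\setminus U$ by an open path in $\Lambda\setminus U$, possibly of length zero. Define
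\[
Z=Z(A,U)=\begin{cases}\infty&\text{if $A\cap U\ne\emptyset$ or $|X|\ge n$,}\\
\text{the number of edges of $G$ between $X$ and $U$}&\text{otherwise.}\end{cases}
\]
Both $X$ and $Z$ depend only on the states of edges with both endpoints in $\Lambda\setminus U$. We use the convention $(1-p)^\infty=0$.

In our application $U$ will be a set of vertices already known to lie in large clusters. The next lemma finds a segment of a spoke that is likely to reach $D$, and is also likely either to reach $U$ or to have a large cluster of its own.

\begin{lem}\label{lem:mid}
Let $U\subseteq\Lambda$ be deterministic. Every spoke whose first vertex is not in $U$ contains a set $A$ of $r+1$ consecutive vertices such that
\[
\p_p\bigl(X(A,U)\cap D=\emptyset\bigr)\le\exp(-\eta^{-2})
\qquad\text{and}\qquad
\e_p\bigl[(1-p)^{Z(A,U)}\bigr]\le\exp(-\eta^{-2}).
\]
\end{lem}

\begin{proof}
Write $\varepsilon=\exp(-\eta^{-2})$. For $A\subseteq\Lambda$ and $X=X(A,U)$, consider the events
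\begin{align*}
F(A)&=\{X\cap D=\emptyset\},\\
F'(A)&=\{A\cap U=\emptyset,\ |X|<n,\text{ and all edges between $X$ and $U$ are closed}\}.
\end{align*}
Both events are decreasing in the configuration, and both shrink when $A$ grows. Conditioning on the edges inside $\Lambda\setminus U$ shows that $\p_p(F'(A))=\e_p[(1-p)^{Z(A,U)}]$.

Let $A_1,\dots,A_J$ be the sets of $r$ consecutive vertices of the spoke, in order, and note that $J\ge2$. Suppose that $F(A_j)$ and $F'(A_j)$ both occur. Then $A_j\subseteq X$, and every vertex of $X$ is at distance at least $2$ and less than $2n+r$ from $W$. So every edge of $\partial X$ leads to $U$ or to $\Lambda\setminus U$, and in both cases it is closed. Thus $K_{A_j}=X$, which has fewer than $n$ vertices. By Harris's inequality and $\Reach(p,\eta,r,n)$,
\begin{equation}\label{eq:sqrt}
\p_p(F(A_j))\,\p_p(F'(A_j))\le\p_p\bigl(F(A_j)\cap F'(A_j)\bigr)\le\varepsilon^2.
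\end{equation}

The set $A_1$ contains a vertex of $D\setminus U$, so $\p_p(F(A_1))=0$. The set $A_J$ is at distance at least $n$ from $D$, so $F'(A_J)\subseteq F(A_J)$, and \eqref{eq:sqrt} gives $\p_p(F'(A_J))\le\varepsilon$. Let $j\ge1$ be minimal with $\p_p(F'(A_{j+1}))\le\varepsilon$. Then $\p_p(F(A_j))\le\varepsilon$: this is clear if $j=1$, and follows from minimality and \eqref{eq:sqrt} if $j>1$. The set $A=A_j\cup A_{j+1}$ has both required properties.
\end{proof}

\subsection{Creating touches one at a time}

\begin{proof}[Proof of Proposition~\ref{prop:touches}]
Let $\omega$, $\xi$, and $\zeta$ be independent configurations with parameters $p$, $1-(1-p)^\eta$, and $\eta$. Their union has law $\p_{p'}$. We grow a set $U\subseteq\Lambda$ in rounds, starting with $U=\emptyset$ and with all spokes unused. All choices are made by fixed deterministic rules. The following will hold at the start and after each round that does not fail.
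\begin{itemize}
\item[(a)] Every vertex of $U$ lies in a cluster of at least $n$ vertices in the restriction of $\omega\cup\xi\cup\zeta$ to $\Lambda$.
\item[(b)] We have examined $\omega$ only on edges with an endpoint in $U$, $\xi$ only on edges with both endpoints in $U$, and $\zeta$ only on used spokes.
\end{itemize}
We stop as soon as a round fails or at least $t$ edges of $\partial W$ have an endpoint in $U$. In the latter case (a) gives $\Psi_n(W;\omega\cup\xi\cup\zeta)\ge t$. A round has three steps.
\begin{enumerate}
\item \emph{Find a seed.} Choose $\ell$ unused spokes that do not start in $U$, and mark them as used. On each, take the segment given by Lemma~\ref{lem:mid} for the current $U$, and examine $\zeta$ on its $r$ edges. The round fails if no segment is entirely $\zeta$-open. Otherwise let $A$ be the vertex set of the first one that is.
\item \emph{Grow it.} Determine $X=X(A,U)$ and $Z=Z(A,U)$ in $\omega$, by examining the edges inside $\Lambda\setminus U$ that have an endpoint in $X$. The round fails if $X\cap D=\emptyset$.
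\item \emph{Attach it.} Examine $\xi$ on the edges between $X$ and $U$. The round fails if $Z<\infty$ and all these edges are $\xi$-closed. Otherwise replace $U$ by $U\cup X$.
\end{enumerate}

Consider a round that does not fail. Property (b) is preserved because all of $X$ is added to $U$. For (a), note that $A\cup X$ is connected in the restriction of $\omega\cup\zeta$ to $\Lambda$. This set has at least $n$ vertices, or meets the old $U$, or is joined to the old $U$ by a $\xi$-open edge. In each case (a) is preserved.

Such a round also adds a new vertex of $D$ to $U$, so it increases the number of edges of $\partial W$ with an endpoint in $U$. Hence there are at most $t$ rounds. When a round begins, at most $(t-1)\ell$ spokes have been used and fewer than $t$ spokes start in $U$. Step 1 therefore always has $\ell$ spokes available.

Finally, condition on everything examined before a given round. By (b) and the edge-disjointness of the spokes, none of the following has been examined: $\zeta$ on the unused spokes, $\omega$ inside $\Lambda\setminus U$, and $\xi$ on $\partial U$. These variables are therefore still independent, with their original laws. Step 1 fails with probability $(1-\eta^r)^\ell\le e^{-1/\eta}$. Given its outcome $A$, the pair $(X,Z)$ has the same law as in Lemma~\ref{lem:mid}, since it depends only on $\omega$ inside $\Lambda\setminus U$. So the round fails at step 2 with probability at most $\exp(-\eta^{-2})\le e^{-1/\eta}$. By Jensen's inequality, it fails at step 3 with probability at most
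\[
\e_p\bigl[(1-p)^{\eta Z}\bigr]\le\e_p\bigl[(1-p)^{Z}\bigr]^{\eta}\le e^{-1/\eta}.
\]
Each of the at most $t$ rounds thus fails with conditional probability at most $3e^{-1/\eta}$, and the proposition follows.
\end{proof}

\section{From touches to volume}\label{sec:volume}

We now show that a cluster with many $n$-touches is very likely to have many more than $n$ vertices. This is where the induction gains a scale.

\begin{lem}\label{lem:volume}
Fix a configuration $\omega$ on a graph $G$, a finite set $S$, and positive integers $n$ and $t$. Let $\sigma$ be a percolation configuration with parameter $\eta$, and let $K$ be the union of the clusters of $\omega\cup\sigma$ that meet $S$. Then
\[
\p\bigl(|K|\le\eta tn/2\ \text{ and }\ \Psi_n(K;\omega)\ge t\bigr)\le e^{-\eta t/8}.
\]
\end{lem}

\begin{proof}
We explore $K$, starting from the union $Y$ of the $\omega$-clusters that meet $S$. As long as $Y$ is finite and $\partial Y$ contains an untested edge, test the first such edge in a fixed enumeration of $E$. If it is $\sigma$-open, call the test successful and add to $Y$ the $\omega$-cluster of the endpoint outside $Y$.

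Call a test \textbf{heavy} if the $\omega$-cluster of that outer endpoint has at least $n$ vertices. Whether a test is heavy is known before its outcome is revealed. So the outcomes of the successive heavy tests, continued by independent coin tosses if they run out, are independent Bernoulli variables with parameter $\eta$.

Suppose that the event in the lemma occurs. Then the exploration ends with $Y=K$ and with every edge of $\partial K$ tested. Each $n$-touch of $K$ was the subject of a heavy test, so there were at least $t$ heavy tests. Since $Y$ is always a union of $\omega$-clusters, each successful heavy test added at least $n$ new vertices to $Y$. So at most $\eta t/2$ of the first $t$ heavy tests succeeded. By the Chernoff bound, $\p(\operatorname{Bin}(t,\eta)\le\eta t/2)\le e^{-\eta t/8}$.
\end{proof}

Comparing this with Proposition~\ref{prop:touches} proves the induction step, and so completes the proof of Theorem~\ref{thm:main}.

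\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\eta^{-60r}\le m\le n^{11/10}$, and put $t=\lceil10m^{1/10}/\eta\rceil\le11m^{1/10}/\eta$. The upper bound on $m$ gives $m^{9/10}\le n$, and hence
\begin{equation}\label{eq:small}
m\le m^{1/10}n\le\eta tn/2.
\end{equation}
The lower bound on $m$ gives $m^{1/10}\ge\eta^{-6r}\ge\eta^{-r-5}\ge132\,\eta^{-r-2}$. So by \eqref{eq:iso}, every finite set $W'$ of at least $m$ vertices has
\[
|\partial W'|\ge\tfrac16m^{1/5}\ge22\,m^{1/10}\eta^{-r-2}\ge2t\eta^{-r-1}.
\]
Proposition~\ref{prop:touches} therefore applies to every $W$ with $|W|=m$. Since $\eta\le1/10$, it gives
\begin{equation}\label{eq:lower}
\p_{p'}(\Psi_n(W)\ge t)\ge\bigl(1-3e^{-1/\eta}\bigr)^t\ge\exp\bigl(-6te^{-1/\eta}\bigr)\ge e^{-\eta t/40}.
\end{equation}

Let $\omega$ and $\sigma$ be independent configurations with parameters $p'$ and $\eta$, so that $\omega\cup\sigma$ has parameter $\varphi_\eta(p)$. Let $K$ be the union of the clusters of $\omega\cup\sigma$ that meet $S$. For fixed $W$, the event $\{K=W\}$ depends only on edges with an endpoint in $W$, so it is independent of $\Psi_n(W;\omega)$. By Lemma~\ref{lem:volume}, \eqref{eq:small}, and \eqref{eq:lower},
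\begin{align*}
e^{-\eta t/8}\ge\p\bigl(|K|=m,\ \Psi_n(K;\omega)\ge t\bigr)
&=\sum_{|W|=m}\p(K=W)\,\p_{p'}(\Psi_n(W)\ge t)\\
&\ge e^{-\eta t/40}\,\p_{\varphi_\eta(p)}(|K_S|=m).
\end{align*}
Hence $\p_{\varphi_\eta(p)}(|K_S|=m)\le e^{-\eta t/10}\le\exp(-m^{1/10})$.
\end{proof}

\section{Closing discussion}

\noindent\textbf{The gap at $1$.}
That $p_c<1$ on $\cG^*$ was first proved in \cite{DGRSY20}. Our proof of this fact used only \eqref{eq:iso}, with no transitivity or bound on degrees, and the resulting upper bound is a universal constant less than $1$. A universal gap for transitive graphs is already known, even for site percolation \cite{Bas26}. For recent work deducing percolation from isoperimetry alone, see \cite{HST26} and the references there.

\medskip
\noindent\textbf{What the argument does not give.}
We control only the volumes of clusters, so we do not recover the point-to-point connection estimates that \cite{EH23} proves along the way. The argument also depends on sprinkling, so it does not address the behaviour at $p_c$ itself. Finally, step 3 of the exploration is specific to bond percolation, where every edge examined in $\xi$ becomes internal to $U$. It would be interesting to adapt this step to site percolation, and so shorten the proof in \cite{TN26} as well.

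\end{document}
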